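\documentclass[reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Syl}{Syl}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\St}{\mathrm{St}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bK}{\mathbf{K}}
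\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Sym}{\mathfrak{S}}

\begin{document}

\title{Character conductors and Sylow restrictions in arbitrary finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\chi$ be an irreducible character of a finite group $G$, let $P$ be a Sylow $p$-subgroup of $G$, and let $p^f>1$ be the $p$-part of the conductor of $\chi$. Isaacs and Navarro asked whether $|\Q_{p^f}:\Q_p(\chi_P)|\leq\chi(1)_p$, where $\Q_n$ is the $n$th cyclotomic field. Zhou and Liu proved this for $p$-solvable groups. We prove it for all finite groups when $p\geq5$, and also when $p=3$ does not divide $\chi(1)$. It follows that the conjectures of Navarro and Tiep on the fields of values and the Sylow restrictions of characters of $p'$-degree hold for every odd prime, and that a conjecture of Hung, Navarro and Tiep holds for $p\geq5$.
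\end{abstract}

\keywords{Character conductors, fields of values, Sylow subgroups, Lusztig induction}
\subjclass[2020]{20C15, 20C33, 20D20}

\maketitle

\section{Introduction}

Groups are finite unless we say otherwise; algebraic groups are printed in bold. Fix a prime $p$, write $m_p$ for the $p$-part of an integer $m$, and put $\Q_n=\Q(e^{2\pi i/n})$. The conductor $c(\chi)$ of a character $\chi$ is the least $n$ for which $\Q_n$ contains the field of values $\Q(\chi)$. We call $\chi$ \emph{$p$-rational} if $c(\chi)_p=1$, and \emph{almost $p$-rational} if $c(\chi)_p\leq p$. Adjoining to $\Q_p$ the values of the restriction $\chi_H$ gives the field $\Q_p(\chi_H)$.

Let $\chi\in\Irr(G)$ and $P\in\Syl_p(G)$, and suppose that $c(\chi)_p=p^f>1$. In 2021, G.~Navarro and P.~H.~Tiep conjectured that $\Q_p(\chi_P)=\Q_{p^f}$ whenever $p\nmid\chi(1)$; see \cite[Conjecture~C]{NT21}. In 2024, I.~M.~Isaacs and Navarro \cite{IN} confirmed this for $p$-solvable groups, and N.~N.~Hung \cite{H2} has since done so for finite reductive groups in characteristic $p$. Isaacs and Navarro also proposed a version for characters of any degree, as Question~D of \cite{IN}.

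\begin{question}
With this notation, does $|\Q_{p^f}:\Q_p(\chi_P)|\leq\chi(1)_p$ always hold?
\end{question}

Recently Y.~Zhou and H.~Liu \cite{ZL} showed that it does if $G$ is $p$-solvable. For $p\geq5$ we remove the hypothesis on $G$.

\begin{mainthm}\label{thm:A}
Let $G$ be any finite group, $P\in\Syl_p(G)$ and $\chi\in\Irr(G)$, with $c(\chi)_p=p^f>1$. Suppose that $p\geq5$, or that $p=3$ and $3\nmid\chi(1)$. Then
\[
 |\Q_{p^f}:\Q_p(\chi_P)|\leq\chi(1)_p .
\]
\end{mainthm}

We do not settle the case $p=2$, or the case in which $p=3$ divides $\chi(1)$. In these cases the question remains open for groups that are not $p$-solvable.

Theorem~\ref{thm:A} determines which fields occur as fields of values. Let $F$ be an abelian number field whose conductor has $p$-part $p^f$. Hung, Navarro and Tiep \cite{HNT} showed that if $|F\Q_{p^f}:F|_p\leq p^b$, then $F=\Q(\chi)$ for some irreducible character with $\chi(1)_p=p^b$. Their Conjecture~B is the converse. They proved it for $p$-solvable groups, alternating groups, general linear and unitary groups, and some special linear and unitary groups. If $F=\Q(\chi)$ and $f\geq1$, then
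\[
 |F\Q_{p^f}:F|_p=|F\Q_{p^f}:F\Q_p|\leq|\Q_{p^f}:\Q_p(\chi_P)|,
\]
so the conjecture holds for all $p\geq5$. The case $b=0$ is Conjecture~B3 of \cite{NT21}. It was proved there for $p=2$, and it now holds for every prime.

We obtain Theorem~\ref{thm:A} from a congruence. Write $P^r=\langle x^r\mid x\in P\rangle$.

\begin{mainthm}\label{thm:B}
Under the hypotheses of Theorem~\ref{thm:A}, let $r$ be a power of $p$ with $\chi(1)_p<r<p^f$. Then $p\chi(1)_p$ divides $[\chi_{P^r},1_{P^r}]$.
\end{mainthm}

For characters of $p'$-degree, it follows that the linear constituents of $\chi_P$ already detect the conductor.

\begin{maincor}\label{cor:C}
Let $p$ be odd, let $P\in\Syl_p(G)$, and let $\chi\in\Irr(G)$ have degree prime to $p$, with $c(\chi)_p=p^f>p$. Then the number of linear constituents of $\chi_P$ of order $p^f$, counted with multiplicity, is congruent to $\chi(1)$ modulo $p$.
\end{maincor}

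The idea of studying $[\chi_{P^r},1_{P^r}]$ is due to Zhou and Liu, who built on \cite{IN}. They prove the congruence for $p$-solvable groups and $r=p^{f-1}$ by factoring a primitive character into special characters. In place of this factorization we show that, modulo a suitable ideal, $\chi$ is a multiple of a monomial character of a covering group (Theorem~\ref{thm:model}). Section~\ref{sec:reduction} reduces this to quasisimple groups, and the remaining sections treat these groups using the classification of finite simple groups.

\section{Negligible characters}\label{sec:negligible}

From now on $p$ is odd, and virtual characters have coefficients in the local ring $\Z_{(p)}$. For a power $r>1$ of $p$, let $\sigma_r$ be the Galois automorphism that fixes the roots of unity of $p'$-order and raises those of $p$-power order to the power $1+r$. It has $p$-power order on each $\Q_n$, and it fixes a character $\Psi$ exactly when $c(\Psi)_p\leq r$.

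Let $U$ be a $p$-group and $s\geq1$ a power of $p$. An \emph{$s$-pair} $(L,\mu)$ in $U$ consists of a normal subgroup $L$ generated by the $s$th powers of some elements of $U$, and a $U$-invariant linear character $\mu$ of $L$. For example, $(U^s,1)$ is an $s$-pair. If $\eta$ is a virtual character of $V\leq U$, then
\begin{equation}\label{eq:mackey}
 [(\eta^U)_L,\mu]=|U:VL|\,[\eta_{V\cap L},\mu_{V\cap L}]
 \quad\text{and}\quad |U:VL|\geq\min(s,|U:V|).
\end{equation}
The equality is Mackey's formula. For the inequality, recall that a subgroup of index $h$ in $U$ contains all $h$th powers, and enlarge $V$ to a subgroup of index $\min(s,|U:V|)$.

Our first lemma extends \cite[Lemmas~2.2 and~3.1]{ZL}, by the same method.

\begin{lem}\label{lem:orbit}
Let $(L,\mu)$ be an $s$-pair in $U$, and let $t$ be a power of $p$ with $p\leq t\leq sp$. If $\Psi$ is a $\Q_t$-valued virtual character of $U$ with $\Psi(1)=0$, then $sp/t$ divides $[\Psi_L,\mu]$.
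\end{lem}

\begin{proof}
For $\theta\in\Irr(U)$ let $m_\theta$ be the exponent of $U/\Ker\theta$, and let $u$ be a power of $p$ with $p\leq u\leq m_\theta$. On some cyclic subgroup, $\theta$ has a linear constituent of order $m_\theta$. This constituent has $m_\theta/u$ conjugates under $\langle\sigma_u\rangle$, and all of them lie under the sum of the $\langle\sigma_u\rangle$-orbit of $\theta$. The degree of that sum is a power of $p$, so it is divisible by $m_\theta/u$.

If $\mu=1$, then $-[\Psi_L,\mu]=\sum[\Psi,\theta]\theta(1)$, summed over the $\theta$ with $L\not\leq\Ker\theta$. These satisfy $m_\theta\geq sp$, and grouping them into $\langle\sigma_t\rangle$-orbits gives the result.

If $\mu$ has order $o>1$, then $[\Psi_L,\mu]=\sum[\Psi,\theta]\theta(1)$, summed over the $\theta$ with $\theta_L=\theta(1)\mu$. Some generator $x^s$ of $L$ has order $o$ modulo $\Ker\mu$, so these $\theta$ satisfy $m_\theta\geq so$. Put $u=\max(t,o)$. Then $\sigma_u$ fixes $\Psi$ and $\mu$, so the sum is divisible by $so/u$, which is a multiple of $sp/t$.
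\end{proof}

Call a virtual character $\Psi$ of $G$ \emph{negligible} if $s$ divides $[\Psi_L,\mu]$ for every $s$ and every $s$-pair $(L,\mu)$ in every $p$-subgroup of $G$. Taking $L=1$ shows that then $\Psi(1)=0$. We write $\Psi\equiv\Psi'$ if $\Psi-\Psi'$ is negligible. This certainly holds if $\Psi$ and $\Psi'$ agree on $p$-elements.

\begin{lem}\label{lem:ideal}
\textup{(a)} If $\delta$ is almost $p$-rational, then $\delta\equiv\delta(1)1_G$.

\textup{(b)} Induction, and pull-back along any homomorphism, preserve negligible virtual characters.

\textup{(c)} The negligible virtual characters of $G$ form an ideal.
\end{lem}

\begin{proof}
Part (a) is Lemma~\ref{lem:orbit} with $t=p$.

Let $(L,\mu)$ be an $s$-pair in $U$. If $\Psi$ is pulled back along $\varphi$, then $[\Psi_L,\mu]=0$ unless $\mu$ is trivial on $L\cap\Ker\varphi$, and in that case $(L,\mu)$ maps to an $s$-pair in $\varphi(U)$. This deals with pull-backs. For induction, Mackey's formula reduces us to $\eta^U$, where $\eta$ is negligible on a subgroup $V$ of index $h$ in $U$. If $h\geq s$, use \eqref{eq:mackey}. If $h<s$, then $(L,\mu)$ is an $(s/h)$-pair in $V$, so $s$ divides $h[\eta_L,\mu]=[(\eta^U)_L,\mu]$. This proves (b).

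For (c) we may assume that $G$ is a $p$-group, so that its irreducible characters have the form $\nu^G$ with $\nu$ a linear character of a subgroup $V$. Multiplication by a linear character permutes the $s$-pairs, and $\Psi\nu^G=(\Psi_V\nu)^G$. Now apply (b).
\end{proof}

A \emph{cover} of $G$ is any finite group $\Gamma$ with a surjection $\Gamma\to G$. We view characters of $G$ as characters of $\Gamma$. A character $\Psi$ of $G$ has a \emph{model of order $m$} if
\[
 \Psi\equiv a\lambda^\Gamma
\]
for some cover $\Gamma$, some $a\in\Z_{(p)}$, and some linear character $\lambda$ of $p$-power order $m$ of a subgroup $T\leq\Gamma$. We can always take $T$ to be a $p$-group: if $V\in\Syl_p(T)$, then $\lambda_V$ has order $m$, and $(\lambda_V)^T=\lambda\,(1_V)^T\equiv|T:V|\lambda$.

The next theorem is proved in Sections~\ref{sec:reduction}--\ref{sec:coprime}.

\begin{thm}\label{thm:model}
Let $\chi\in\Irr(G)$. Suppose that $p\geq5$, or that $p=3$ and $3\nmid\chi(1)$. Then $\chi$ has a model of some order $m$ with $c(\chi)_p\leq\max(p,m)$.
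\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:B}, assuming Theorem~\ref{thm:model}]
Passing to a cover does not change the statement. So we may assume that $\chi\equiv a\lambda^G$, where $\lambda$ is a linear character of $T\leq P$. Since $p^f>r\geq p$, we have $o(\lambda)>r$. Write $\chi(1)_p=p^d$ and $L=P^r$. As $\chi(1)=a|G:T|$, the $p$-part of $a|P:T|$ is $p^d$. In particular $r\geq p^{d+1}\geq p|P:T|$.

Modulo $r$ we have $[\chi_L,1_L]=a[(\lambda^G)_L,1_L]$. By Mackey's formula and \eqref{eq:mackey}, the right side is a sum of terms
\[
 a\,|P:VL|\,[(\lambda^g)_{V\cap L},1_{V\cap L}],\qquad V=T^g\cap P.
\]
If $V=T^g$, then $\lambda^g$ is nontrivial on $V^r\leq V\cap L$, and the term is zero. Otherwise $|P:V|\geq p|P:T|$. Then $p|P:T|$ divides $|P:VL|$ by \eqref{eq:mackey}, and the term is divisible by $p^{d+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}, assuming Theorem~\ref{thm:model}]
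The field $\Q_p(\chi_P)$ lies between $\Q_p$ and $\Q_{p^f}$, so it equals $\Q_t$ for a power $t\geq p$ of $p$. Suppose that $p^f/t>\chi(1)_p$, and put $r=p^{f-1}$. Then $r>\chi(1)_p$, so $p\chi(1)_p$ divides $[\chi_{P^r},1_{P^r}]$ by Theorem~\ref{thm:B}. By Lemma~\ref{lem:orbit}, $p^f/t$ divides $[\chi_{P^r},1_{P^r}]-\chi(1)$. Hence $p\chi(1)_p$ divides $\chi(1)$, which is absurd.
\end{proof}

\section{Reduction to quasisimple groups}\label{sec:reduction}

We first isolate the property of quasisimple groups that we need.

\begin{defn}\label{def:adm}
Let $S$ be quasisimple and $\theta\in\Irr(S)$. We call $\theta$ \emph{admissible} if there are a group $A$ with $S\unlhd A$, an extension $\hat\theta$ of $\theta$ to $A$, a subgroup $B$ with $A=SB$, and a linear character $\lambda$ of $B$ of $p$-power order, with the following properties.
\begin{enumerate}
\item[(A1)] $A$ induces on $S$ a subgroup of $p'$-index in the stabilizer $\Aut(S)_\theta$.
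\item[(A2)] There are almost $p$-rational characters $\pi$ of $A$ and $\delta$ of $B$, with $p\nmid\pi(1)$, such that $\pi\hat\theta=(\lambda\delta)^A$ on $p$-elements.
\item[(A3)] Let $R=\max(p,o(\lambda_{B\cap S}))$, and let $\nu$ be the linear character of $A/S$ with $\nu_B=\lambda^R$. Then $\hat\theta^{\sigma_R}=\nu\hat\theta$.
\end{enumerate}
\end{defn}

Note that (A3) gives $c(\theta)_p\leq R$, and that $\Aut(S)$ preserves admissibility.

\begin{thm}\label{thm:simple}
Let $S$ be the universal covering group of a nonabelian simple group, and let $\theta\in\Irr(S)$. Suppose that $p\geq5$, or that $p=3$ and $3\nmid\theta(1)$. Then $\theta$ is almost $p$-rational or admissible.
\end{thm}

To deduce Theorem~\ref{thm:model}, we use two lemmas on covers.

\begin{lem}\label{lem:induce}
If a character $\psi$ of $H\leq G$ has a model of order $m$, then so does $\psi^G$.
\end{lem}

\begin{proof}
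Suppose that the model is defined on the cover $\tilde H$ of $H$. A transversal containing $1$ gives an embedding $G\leq H\wr\Sym_n$, where $n=|G:H|$. Let $\Gamma$ be the preimage of $G$ in $\tilde H\wr\Sym_n$, and let $H_1$ be the preimage of $H$ in $\Gamma$. The first coordinate is a surjective homomorphism $H_1\to\tilde H$ that is compatible with the maps to $H$. Pull the model back to $H_1$ and induce it to $\Gamma$, using Lemma~\ref{lem:ideal}(b).
\end{proof}

\begin{lem}\label{lem:extend}
Let $N\unlhd G$, let $\theta\in\Irr(N)$ be $G$-invariant, and let $R\geq p$ be a power of $p$ with $c(\theta)_p\leq R$. Then $G$ has a cover $\Gamma$ in which $N$ lifts isomorphically to a normal subgroup, and $\theta$ has an extension $\alpha$ to $\Gamma$ with $c(\alpha)_p\leq R$.
\end{lem}

\begin{proof}
After passing to a central extension as in \cite[Theorem~5.6]{Nav}, we may assume that $\theta$ has an extension $\alpha_0$ to $G$. By Gallagher's theorem, $\alpha_0^{\sigma_R}=\nu\alpha_0$ for a unique linear character $\nu$ of $G/N$. Since $\sigma_R$ has $p$-power order on $\Q_{|G|}$ and fixes the $p'$-part of $\nu$, that $p'$-part is trivial. Let
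\[
 \Gamma=\{(g,c)\in G\times\mathbb{C}^\times\mid c^R\nu(g)=1\},\qquad \kappa(g,c)=c.
\]
Then $N\times1\unlhd\Gamma$ and $\kappa^{\sigma_R}=\kappa\nu^{-1}$, so $\sigma_R$ fixes $\alpha=\kappa\alpha_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:model}, assuming Theorem~\ref{thm:simple}]
We use induction on $\chi(1)$. The inductive hypothesis and Theorem~\ref{thm:simple} will be applied only to characters whose degrees divide $\chi(1)$. A linear character is congruent to its $p$-part, which gives the required model. If $\chi=\psi^G$, then $c(\chi)$ divides $c(\psi)$. By Lemma~\ref{lem:induce}, we may therefore assume that $\chi$ is nonlinear, faithful and primitive. Then $Z(G)$ is cyclic and contains every abelian normal subgroup. Let $N$ be minimal among the noncentral normal subgroups of $G$. Then $\chi_N$ is a multiple of some $\vartheta\in\Irr(N)$, and $\vartheta(1)>1$.

If $N'<N$, then $N'$ is central, so $N$ is nilpotent of class $2$ and, by minimality, has prime power order. If $N$ is a $p$-group, the solutions of $x^p=1$ form a noncyclic characteristic subgroup, which must be $N$. So $\vartheta$ is almost $p$-rational whenever $N'<N$.

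If $N'=N$, then $N$ is a central product of $k$ quasisimple groups permuted transitively by $G$. The action of $G$ lifts to the universal covering group $S^k$ of $N$. We identify its factors so that $\vartheta$ inflates to $\theta\times\dots\times\theta$ with $\theta\in\Irr(S)$. By Theorem~\ref{thm:simple}, either $\vartheta$ is almost $p$-rational or $\theta$ is admissible.

Put $R=p$ if $\vartheta$ is almost $p$-rational, and otherwise take $R$ from Definition~\ref{def:adm}. Passing to the cover in Lemma~\ref{lem:extend}, we have $\chi=\alpha\beta$, where $\alpha$ extends $\vartheta$, $c(\alpha)_p\leq R$ and $\beta\in\Irr(G/N)$. By induction $\beta$ has a suitable model on a cover $\Gamma$ of $G/N$. We replace $G$ by the fibre product of $G$ and $\Gamma$ over $G/N$. Then $\beta\equiv b\mu^G$, where $b\in\Z_{(p)}$, $\mu$ is a linear character of a $p$-subgroup $X/N$ of $G/N$, and $c(\beta)_p\leq\max(p,o(\mu))$. Hence
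\[
 \chi\equiv b(\alpha_X\mu)^G\qquad\text{and}\qquad c(\chi)_p\leq\max(R,o(\mu)).
\]
By Lemma~\ref{lem:induce}, it is enough to find a model of $\alpha_X\mu$ whose order $m$ satisfies
\begin{equation}\label{eq:goal}
 \max(R,o(\mu))\leq\max(p,m).
\end{equation}
If $R=p$, then $\alpha_X\mu\equiv\alpha(1)\mu$ is such a model. So assume that $R>p$, and use the notation of Definition~\ref{def:adm}.

The group $X$ acts on $S^k$ through $\Aut(S)_\theta\wr\Sym_k$, and it induces a $p$-group of outer automorphisms. By (A1) and Sylow's theorem, we can adjust our identifications so that every automorphism induced by $X$ is also induced by $A\wr\Sym_k$. Let $Y$ be the group of pairs in $X\times(A\wr\Sym_k)$ whose two entries induce the same automorphism of $S^k$. Then $Y$ is a cover of $X$, and $S^k$ embeds diagonally in $Y$ as a normal subgroup. If $T\leq Y$ is the preimage of $B\wr\Sym_k$, then $Y=S^kT$.

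For a character $\xi$ of $A$ or $B$, let $\xi_*$ be the natural extension of $\xi\times\dots\times\xi$ to the wreath product, pulled back to $Y$ or $T$. Its value at an element is the product of the values of $\xi$ at the cycle products, and the cycle products of a $p$-element are $p$-elements. The map $\xi\mapsto\xi_*$ commutes with products, with Galois automorphisms and with induction. Thus (A2) gives $\pi_*\hat\theta_*=(\lambda_*\delta_*)^Y$ on $p$-elements. By Lemma~\ref{lem:ideal},
\[
 \hat\theta_*\equiv a(\lambda_*)^Y,\qquad a=(\delta(1)/\pi(1))^k\in\Z_{(p)}.
\]

Both $\alpha$ and $\hat\theta_*$ extend $\theta\times\dots\times\theta$ to $Y$. So they differ by a linear character of $Y/S^k$, whose $p$-part we call $\kappa$. Since $\sigma_R$ fixes $\alpha$, (A3) and Gallagher's theorem give $\kappa^R\nu_*=1$. Put $\rho=\kappa_T\lambda_*$. Then $\rho^R=1$, and
\[
 \alpha_X\mu\equiv a(\rho\mu_T)^Y .
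\]
Let $m=o(\rho\mu_T)$. On $(B\cap S)^k$ both $\kappa$ and $\mu$ are trivial, while $\lambda_*$ has order $R$. So $m\geq R$. Also $o(\mu_T)=o(\mu)$, because $Y=S^kT$. If $o(\mu)>R$, it follows that $m=o(\mu)$. This proves \eqref{eq:goal}.
\end{proof}

\section{Groups of Lie type}\label{sec:lie}

We use the standard theory of finite reductive groups \cite{CE,GM}. Let $\bG$ be connected reductive in characteristic $\ell\neq p$, with Steinberg endomorphism $F$ and dual group $\bG^*$. We write $G=\bG^F$, and likewise for subgroups and duals. Rational Lusztig series are denoted by $\cE(G,s)$. If $\bL$ is an $F$-stable Levi subgroup and $t\in L^*$ is central in $\bL^*$, then $\hat t$ is the associated linear character of $L$, of order $o(t)$. When $C_{\bG^*}(s)\leq\bL^*$, Lusztig induction $\pm R_L^G$ is a bijection $\cE(L,s)\to\cE(G,s)$ which does not depend on the parabolic subgroup used; see \cite[Section~7]{BDR}.

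By \cite[Theorem~6.30]{I}, an invariant $p$-rational irreducible character of a normal subgroup of $p$-power index has a unique $p$-rational extension. We write $\St_G$ for the Steinberg character of $G$ and also for these extensions of it, which are rational by uniqueness.

\begin{prop}\label{prop:lusztig}
Suppose that $F=F_0^k$, where $F_0$ is a Steinberg endomorphism and $k$ is a power of $p$, and let $\bL$ be an $F_0$-stable Levi subgroup. Put $\hat G=G\rtimes\langle\phi\rangle$ and $\hat L=L\rtimes\langle\phi\rangle$, where $\phi$ has order $k$ and acts as $F_0$. Let $\psi\in\cE(L,s)$ with $C_{\bG^*}(s)\leq\bL^*$, and let $\hat\psi$ be an extension of $\psi$ to $\hat L$. Then $\theta=\pm R_L^G(\psi)$ has an extension $\hat\theta$ to $\hat G$ such that $\Q(\hat\theta)\subseteq\Q(\hat\psi)$ and
\[
 \St_G\,\hat\theta=(\St_L\,\hat\psi)^{\hat G}\quad\text{on $p$-elements.}
\]
\end{prop}

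\begin{proof}
We use restriction of scalars, following Ruhstorfer \cite[Section~5]{Ru}. Put $\bH=\bG^k$ and $\bM=\bL^k$. Let $\tau$ be the cyclic shift of the factors, and let $F'=\tau^{-1}\circ(F_0\times\dots\times F_0)$. The first projection identifies $\bH^{F'}\langle\tau\rangle$ with $\hat G$, and $\bM^{F'}\langle\tau\rangle$ with $\hat L$. If $\mathbf{P}$ is a parabolic subgroup with Levi complement $\bL$, then $\mathbf{P}^k$ is $\tau$-stable. So $\tau$ acts on the Deligne--Lusztig variety $\mathbf{Y}$ of $\bM\leq\mathbf{P}^k$. If $V$ affords $\hat\psi$, then each $H_c^i(\mathbf{Y})\otimes_LV$ is a $\hat G$-module.

By the theorem of Bonnaf\'e and Rouquier \cite[Th\'eor\`eme~11.8]{BR}, applied with a coefficient prime not dividing $|G|$, this module is zero unless $i=\dim\mathbf{Y}$. In that degree it affords $\theta$ on $G$; see \cite[Section~5]{Ru}. Let $\hat\theta$ be its character. Lefschetz numbers are integers, so $\Q(\hat\theta)\subseteq\Q(\hat\psi)$.

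Up to sign, $\hat\theta$ is the Lusztig induction of $\hat\psi$ in the disconnected group $\bH\langle\tau\rangle$, in which $p$-elements are semisimple. For a $p$-element $x\in\hat G$, put $\bK=C^\circ_{\bH}(x)$ and $h_{\bH}(x)=\varepsilon_{\bH}\varepsilon_{\bK}|\bK^{F'}|_\ell$, where $\varepsilon$ is $-1$ raised to the $F'$-rank. Define $h_{\bM}$ in the same way. At a semisimple element, the character formula of Digne and Michel \cite[Proposition~2.6]{DM} reads
\[
 h_{\bH}(x)\,\hat\theta(x)=\frac1{|L|}\sum_{g\in G,\ x^g\in\hat L}h_{\bM}(x^g)\,\hat\psi(x^g).
\]
By \cite[Proposition~3.18]{DM}, $h_{\bH}$ and $h_{\bM}$ are the values of $\St_G$ and $\St_L$. No further sign occurs: since $\tau$ has odd order, passing to the centralizer of a power of $\tau$ does not change the parity of the $F'$-rank. (These two formulas are stated in \cite{DM} for Frobenius endomorphisms. The proofs are the same for Steinberg endomorphisms.)
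\end{proof}

\begin{prop}\label{prop:levi}
Let $S=\bG^F$ be quasisimple, where $\bG$ is simple and simply connected and $p\nmid\ell\,|Z(\bG)|$. Let $\theta\in\cE(S,s)$, and let $t$ be the $p$-part of $s$. Then $\theta$ is admissible if the following conditions hold.
\begin{enumerate}
\item[(a)] A Sylow $p$-subgroup of $\Out(S)_\theta$ is generated by a Steinberg endomorphism $F_0$ with $F_0^k=F$, where $k$ is a power of $p$.
\item[(b)] $\bL^*=C_{\bG^*}(t)$ is a Levi subgroup, and the character $\delta\in\cE(L,st^{-1})$ with $\theta=\pm R_L^S(\hat t\delta)$ is $p$-rational.
\end{enumerate}
Moreover, \textup{(b)} holds if $C_{\bG^*}(t)$ lies in a Levi subgroup for which $p$ is a good prime.
\end{prop}

\begin{proof}
Since $p\nmid|Z(\bG)|$, the group $C_{\bG^*}(t)$ is connected. As $F_0$ fixes $\theta$, its dual $F_0^*$ fixes the class of $s$ \cite[Proposition~7.2]{Ta}, and hence that of $t$. By Lang's theorem the $\bG^*$-class of $t$ contains an $F_0^*$-fixed element, and this element is $S^*$-conjugate to $t$. So we may assume that $F_0^*$ fixes $t$, and that $F_0$ fixes $\bL$ and $\hat t$. The map $\delta\mapsto\pm R_L^S(\hat t\delta)$ is injective on the union of the series of $p'$-elements, and it commutes with $F_0$. Thus $F_0$ fixes $\delta$.

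Put $A=S\langle\phi\rangle$ and $B=L\langle\phi\rangle$. Extend $\hat t$ to a character $\lambda$ of $B$ with $\lambda(\phi)=1$, and let $\hat\delta$ be the $p$-rational extension of $\delta$. Apply Proposition~\ref{prop:lusztig} to $\lambda\hat\delta$. This gives (A2), with the characters $\St_S$ and $\St_L\hat\delta$. It also gives (A3), with $\nu=1$. Condition (a) gives (A1).

For the last assertion, recall that for a good prime $p$ the connected centralizer of a $p$-element is a Levi subgroup \cite[Proposition~13.16]{CE}. So $\bL^*$ is a Levi subgroup, and $p$ is good for $\bL$. Let $x\in L$, with $p$-part $y$. As $[\bL,\bL]$ is simply connected, $\bM=C_{\bL}(y)$ is connected, and so it is a Levi subgroup. It contains the connected centralizer of the semisimple part of $x$. By the character formula for Lusztig restriction, $\delta(x)=\xi(x)$, where $\xi={}^*R_M^L(\delta)$. The constituents of $\xi$ lie in series of $p'$-elements, so the central $p$-element $y$ is in their kernels. Hence $\delta(x)=\xi(xy^{-1})$, which is $p$-rational.
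\end{proof}

At bad primes we use the following known fact.

\begin{lem}\label{lem:SV}
Suppose that $Z(\bG)$ is connected and that $F$ is a Frobenius endomorphism. If $p^2\nmid o(s)$, then all characters in $\cE(G,s)$ are almost $p$-rational.
\end{lem}

\begin{proof}
Let $\sigma$ raise $|G|$th roots of unity to the power $j$. By \cite{SV}, it sends the character with Jordan decomposition $(s,\upsilon)$ to the one with Jordan decomposition $(s^j,\upsilon^\sigma)$. By \cite{Ge}, unipotent characters have values in $\Q_{60}(\sqrt\ell)$. For $\sigma=\sigma_p$ we get $s^j=s$ and $\upsilon^\sigma=\upsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple} for $p\geq5$]
The irreducible characters of $2.\mathrm{A}_n$ have rational or quadratic fields of values, so $\sigma_p$ fixes them. By \cite{Atlas}, the Tits group and the groups with exceptional Schur multipliers have no elements of order $p^2$. Among the sporadic groups, such elements occur only for $p=5$, in $Ly$, $HN$, $B$ and $M$. In these four cases $S$ has fewer than five classes of elements of order divisible by $25$, so $\sigma_5$ fixes every class and every character. For groups of Lie type in odd characteristic $p$, all characters are almost $p$-rational by \cite[Theorem~1.3 and Proposition~10.12]{TZ}; see also \cite[Remark~4.4]{H2}.

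There remains $S=\bG^F$, with $\bG$ simple and simply connected in characteristic $\ell\neq p$. Type $A$ is dealt with in Proposition~\ref{prop:typeA} below. In the other types, $p$ divides neither $|Z(\bG)|$ nor the order of a symmetry of the Dynkin diagram. So the Sylow $p$-subgroups of $\Out(S)$ are cyclic groups of field automorphisms \cite[Theorem~2.5.12]{GLS}, and condition (a) of Proposition~\ref{prop:levi} holds for an $\Aut(S)$-conjugate of $\theta$. Condition (b) holds unless $p=5$, $\bG$ has type $E_8$ and $t$ is isolated. In that case $t^5=1$, and Lemma~\ref{lem:SV} applies.
\end{proof}

\section{Linear and unitary groups}\label{sec:typeA}

Write $\GL_n^\epsilon(q)$ and $\SL_n^\epsilon(q)$ for the linear groups if $\epsilon=1$, and for the unitary groups if $\epsilon=-1$. Here $p$ can divide the order of the centre, so we work in the general linear or unitary group. We shall apply Proposition~\ref{prop:lusztig} to one coset at a time. The following variant of a standard fact about real characters makes the resulting extensions fit together.

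If $\gamma$ is an automorphism with $\gamma^2=1$, call a character $\xi$ \emph{$\gamma$-real} if $\xi\circ\gamma=\bar\xi$. Products and Galois conjugates of $\gamma$-real characters are $\gamma$-real.

\begin{lem}\label{lem:real}
Let $M\unlhd X$ have $p$-power index. Let $\gamma\in\Aut(X)$ satisfy $\gamma^2=1$, stabilize $M$ and act trivially on $X/M$. Then every $X$-invariant $\gamma$-real $\xi\in\Irr(M)$ has a unique $\gamma$-real extension to $X$.
\end{lem}

\begin{proof}
Let $M_1/M$ be a normal subgroup of order $p$ of $X/M$. The involution $\eta\mapsto\bar\eta\circ\gamma$ permutes the $p$ extensions of $\xi$ to $M_1$, and it inverts $\Irr(M_1/M)$. As $p$ is odd, it fixes exactly one extension. It commutes with the action of $X$, so this extension is $X$-invariant. Now use induction on $|X:M|$.
\end{proof}

\begin{prop}\label{prop:typeA}
Let $S=\SL_n^\epsilon(q)$ be quasisimple, and let $p$ be an odd prime not dividing $q$. Then every $\theta\in\Irr(S)$ is admissible.
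\end{prop}

\begin{proof}
Let $\bG=\GL_n$ and $G=\GL_n^\epsilon(q)$, and let $\gamma$ be the inverse transpose map. Write $q=q_0^k$ with $k$ a power of $p$. Let $F_0$ raise matrix entries to the power $q_0$, followed by $\gamma$ if $\epsilon=-1$. We choose $k$ so that $F_0$ generates the Sylow $p$-subgroup of the group of field and graph automorphisms that stabilize the $G$-orbit of $\theta$.

Let $C\leq\mathbb{C}^\times$ have order $(q-\epsilon)_p$, let $\iota$ be the inclusion character of $C$, and put $Z=\Hom(G/S,C)$. The group $\Irr(G/S)$ is transitive on the irreducible characters of $G$ over $\theta$, so the number of $Z$-orbits on them is prime to $p$. Choose $\vartheta\in\Irr(G)$ over $\theta$ in an $F_0$-stable $Z$-orbit.

\smallskip\noindent\emph{Step 1. The group $\hat G$.}
By \cite[Section~1]{FS}, we have $\vartheta=\pm R_L^G(\psi)$ with $\psi=\hat s\upsilon$, where $\bL^*=C_{\bG^*}(s)$ and $\upsilon$ is a unipotent, hence rational, character of $L$. The pair $(\bL,\psi)$ is unique up to $G$-conjugacy, $\psi$ determines $\hat s$ and $\upsilon$, and the stabilizer of $\psi$ in $N_G(\bL)$ is $L$.

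After conjugating in $\bG$, we may assume that $\bL$ is block diagonal and that $G=\bG^F$ with $F=wF_0^k$. Here $N_{\bG}(\bL)=\bL\rtimes W$ for a group $W$ of permutation matrices, and $w\in W$ acts by conjugation. This changes the automorphism of $G$ induced by $F_0$ only by an inner one. The maps $F_0$ and $\gamma$ centralize $W$, and $N_G(\bL)=L\rtimes W_0$, where $W_0=C_W(w)$.

Regard $F_0$ as a generator of an infinite cyclic group, and put
\[
 E=(W_0\times\langle F_0\rangle)/\langle wF_0^k\rangle .
\]
This finite group acts on $G$ and $L$, and $E/W_0$ is cyclic of order $k$. The group $Z\rtimes E$ acts on $G\times C$, where $E$ centralizes $C$ and $z\in Z$ sends $(g,c)$ to $(g,z(g)c)$. Let $D$ be the stabilizer of $\psi\times\iota$ in $Z\rtimes E$. Then $D$ fixes $\vartheta\times\iota$, and $D\cap W_0=1=D\cap Z$. By the uniqueness of $(\bL,\psi)$ and the choice of $\vartheta$, the map $D\to E/W_0$ is onto. Its kernel $D_0\leq Z\times W_0$ projects isomorphically onto the stabilizer $Z_\vartheta$ of $\vartheta$ in $Z$, again by this uniqueness. In particular $D$ is a $p$-group. Put
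\[
 \hat G=(G\times C)\rtimes D,\qquad \hat L=(L\times C)\rtimes D .
\]
Since $G=SL$, we have $\hat G=S\hat L$.

\smallskip\noindent\emph{Step 2. The extensions.}
Extend $\gamma$ to $\hat G$ by letting it invert $C$ and centralize $D$. Every element of $G$ or $L$ is conjugate in that group to its transpose. So all characters of $G\times C$ and $L\times C$ are $\gamma$-real. Let $\Theta$ be the $\gamma$-real extension of $\vartheta\times\iota$ to $\hat G$.

Write $\psi=\lambda_0\delta_0$, where $\lambda_0$ is the $p$-part of $\hat s$. Both $\lambda_0\times\iota$ and $\delta_0\times1$ are $D$-invariant. Let $\lambda$ be the extension of the first to $\hat L$ that is trivial on $D$, and let $\delta$ be the $\gamma$-real extension of the second. Then $\lambda$ is $\gamma$-real, and $\delta$ is $p$-rational by uniqueness. In the same way, the rational extensions $\St_G$ and $\St_L$ of $\St_G\times1$ and $\St_L\times1$ are $\gamma$-real.

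Let $R=\max(p,o(\lambda_{L\cap S}))$, and let $\nu$ be the linear character of $\hat G/S$ that extends $\lambda^R$. Since $\psi^{\sigma_R}=\nu_L\psi$, we have $\vartheta^{\sigma_R}=\nu_G\vartheta$. So $\nu^{-1}\Theta^{\sigma_R}$ is a $\gamma$-real extension of $\vartheta\times\iota$, and therefore
\begin{equation}\label{eq:galois}
 \Theta^{\sigma_R}=\nu\Theta .
\end{equation}

\smallskip\noindent\emph{Step 3. Let a $p$-element $x\in\hat G$ act on $G\cong(G\times C)/C$. Then every $x$-fixed element of $G/S$ lifts to an $x$-fixed element of $G$.}

Let $j$ be the order of the image of $x$ in $E/W_0$. Replacing $x$ by another generator of $\langle x\rangle$, we may assume that it acts as the Frobenius endomorphism $F_1=gF_0^{k/j}$, with $g\in G$. Then $F_1^j=yF$ for some $y\in G$. Conjugation by $y$ has $p$-power order on $G$, so $y$ is semisimple. As $F_1$ commutes with $F$, it stabilizes $\bK=C_{\bG}(y)$, and $\bK^{F_1}$ consists of $x$-fixed elements of $G$. The determinant maps $\bK$ onto $\GL_1$, with connected kernel $C_{\SL_n}(y)$. By Lang's theorem it is onto on $F_1$-fixed points, as required.

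\smallskip\noindent\emph{Step 4. On the $p$-elements of $\hat G$ we have}
\begin{equation}\label{eq:formula}
 \St_G\,\Theta=(\St_L\,\lambda\delta)^{\hat G}.
\end{equation}

Call the right side $\Phi$. Let $x$ be a $p$-element of $(G\times C)d$, where $d=ze\in D$ with $z\in Z$ and $e\in E$. Let $j$ be the order of $e$ modulo $W_0$. Then $d^j\in D_0$, and its component in $Z$ is the composite of $z$ with the norm map $u\mapsto u\,e(u)\cdots e^{j-1}(u)$ of $G/S$. This is a norm map between groups of rational points of a torus, so its image is the group of all $e$-fixed points of $G/S$. Thus $d^j=1$ if and only if $z$ is trivial on those fixed points.

Suppose that $d^j\neq1$. By Step~3 there is an $x$-fixed $g\in G$ with $z(g)\neq1$. Then the commutator of $x$ and $g$ in $\hat G$ is a nontrivial element of $C$. Both sides of \eqref{eq:formula} lie over the faithful character $\iota$ of the central subgroup $C$, so both vanish at $x$.

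Suppose that $d^j=1$. Then $z=z_1\,e(z_1)^{-1}$ for some $z_1\in Z$, so $d$ is $Z$-conjugate to $e$. This identifies $(G\times C)\langle d\rangle$ with $G\langle e\rangle\times C$, and likewise for $L$. The identification multiplies $\vartheta$ and $\psi$ by the same linear character of $G/S$, and it preserves the Steinberg characters. Since $e^j=1$, the group $\langle e\rangle$ is generated by an endomorphism $F_1=vF_0^{k/j}$ with $v\in W_0$ and $F_1^j=F$. By Proposition~\ref{prop:lusztig}, some extension of $\vartheta\times\iota$ to $(G\times C)\langle d\rangle$ satisfies \eqref{eq:formula} there. So there is a $p$-power root of unity $\zeta$ such that $\Phi=\zeta\,\St_G\Theta$ on the $p$-elements of $(G\times C)d$. Now $\gamma$ preserves this coset, and both $\Phi$ and $\St_G\Theta$ are $\gamma$-real. Evaluating at $\gamma(x)$ gives $\Phi(x)=\bar\zeta\,\St_G(x)\Theta(x)$. Hence $\zeta=1$ or both sides vanish at $x$. This proves \eqref{eq:formula}.

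\smallskip\noindent\emph{Step 5. Descent through the $p$-part of $G/S$.}
If $d=zv\in D_0$, then the permutation matrix $v$ has odd order, so we may regard it as an element of $S$. The element $v^{-1}d$ of $\hat G$ acts on $G\times C$ as $z$ does. These elements form a subgroup $\Delta\cong Z_\vartheta$ of $SD$, normalized by $D$, with $\Delta\cap\hat L=1$. It centralizes $I=\bigcap_{z\in Z_\vartheta}\Ker z$. Let $I_1/S$ be the Sylow $p$-subgroup of $I/S$, and put
\[
 A=(I_1\times C)D,\qquad B_0=A\cap\hat L,\qquad B=B_0\Delta .
\]
Then $A=SB_0$, the quotient $A/S$ is a $p$-group, and $\Delta\unlhd A$. Extend $\lambda$ and $\St_L\delta$ from $B_0\cong B/\Delta$ to characters $\lambda_1$ and $\delta_1$ of $B$ that are trivial on $\Delta$. The character $\nu$ is trivial on $SD$, so $\nu_B=\lambda_1^R$. It follows that $R=\max(p,o((\lambda_1)_{B\cap S}))$.

Let $V$ afford $\Theta$. Let $V_1$ be the space of $\Delta$-fixed vectors, and let $\Theta_1$ be the character of $A$ on $V_1$. The $p$-group $\Delta$ centralizes $S$, so it acts by scalars in the rational character $\St_G$, and hence trivially. Restrict \eqref{eq:galois} and \eqref{eq:formula} to $A$ and average over the cosets of $\Delta$. This gives
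\begin{equation}\label{eq:descent}
 \Theta_1^{\sigma_R}=\nu\Theta_1,\qquad\text{and}\qquad
 \St_G\,\Theta_1=(\lambda_1\delta_1)^A\ \text{ on $p$-elements.}
\end{equation}

\smallskip\noindent\emph{Step 6. Descent through the $p'$-part of $G/S$.}
Let $J/S$ be the $p$-complement of $G/S$, so that $J\leq I$. The group $G/I$ permutes the eigenspaces of $\Delta$ on $V$ regularly, and there are $|Z_\vartheta|$ of them. This is also the number of irreducible constituents of $\vartheta_J$. So $V_1$ is irreducible for $J$. As $J/S$ is cyclic, $V_1$ is a direct sum of pairwise nonisomorphic irreducible $S$-modules, permuted transitively by $J/S$. Their number is prime to $p$. Let $\pi$ be the permutation character of $A$ on these summands.

The $p$-group $A/S$ and the automorphism $\sigma_R$ have commuting actions on the characters of the summands. So they have a common fixed point, which is $G$-conjugate to $\theta$. We may assume that it is $\theta$. Let $\hat\theta$ be the character of $A$ on that summand. It is the only constituent of $\Theta_1$ over $\theta$, so \eqref{eq:descent} gives (A3).

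Let $x\in A$ be a $p$-element. By Glauberman's lemma \cite[Corollary~13.9]{I}, the $x$-fixed elements of $J/S$ are transitive on the $x$-stable summands. By Step~3 they lift to $x$-fixed elements of $J$. These commute with $x$ in $\hat G$, because $Z$ is trivial on $J$. Hence $\Theta_1(x)=\pi(x)\hat\theta(x)$, and \eqref{eq:descent} gives (A2) with the characters $\St_G\pi$ and $\delta_1$.

Finally, the stabilizer $G_\theta$ has index $|Z_\vartheta|\pi(1)$ in $G$, so $I_1$ has $p'$-index in $G_\theta$. Since $D$ maps onto $E/W_0$, the choice of $k$ gives (A1).
\end{proof}

\section{Characters of \texorpdfstring{$p'$}{p'}-degree}\label{sec:coprime}

It remains to treat the prime $3$. We use the following theorem of Navarro and Tiep \cite{NT19} and of Ruhstorfer and Schaeffer Fry \cite{RS}; see also \cite[Section~4]{H1}. If $Q\in\Syl_p(G)$, then $Q/Q'$ is elementary abelian if and only if every irreducible character of $G$ of $p'$-degree is almost $p$-rational.

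\begin{proof}[Proof of Theorem~\ref{thm:simple} for $p=3$]
Let $\bar S=S/Z(S)$ and $Q\in\Syl_3(\bar S)$. Since $S$ is perfect and $3\nmid\theta(1)$, the $3$-part of $Z(S)$ lies in $\Ker\theta$. So $\theta$ is almost $3$-rational if $Q/Q'$ is elementary abelian. This holds for the alternating groups and the groups of Lie type in characteristic $3$. It holds for the sporadic groups and the Tits group too, since their characters of $3'$-degree are almost $3$-rational \cite{Atlas}.

Let $\bar S$ be of Lie type over $\mathbb{F}_q$, where $q\equiv\epsilon\pmod3$ and $\epsilon=\pm1$. The Sylow $3$-subgroups are described in \cite[Section~4.10]{GLS}. In $G_2(q)$, $F_4(q)$, $E_6^\epsilon(q)$ and $E_8(q)$ they have the form $T\rtimes W$, where $T$ lies in a maximal torus and $W$ is a Sylow $3$-subgroup of the Weyl group, acting faithfully. Here $W$ is generated by elements of order $3$, and it contains an element $w$ that satisfies $1+w+w^2=0$ on the torus. Every element of $Tw$ has order $3$, so $Q$ is generated by elements of order $3$. The same is true of $E_6^{-\epsilon}(q)$ and ${}^2F_4(q)$, whose Sylow $3$-subgroups are those of $F_4(q)$ and $G_2(q)$ respectively. It is also true of $\mathrm{L}_3(2)$, $\mathrm{L}_3(4)$, $\mathrm{U}_4(2)$, $\mathrm{U}_6(2)$, $\mathrm{Sp}_6(2)$ and $\mathrm{O}_8^+(2)$. The Suzuki groups have order prime to $3$. We have now covered all groups with exceptional multipliers.

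By Proposition~\ref{prop:typeA}, we are left with $S=\bG^F$ of type $B_n$, $C_n$, $D_n$ or $E_7$. We use the notation of Proposition~\ref{prop:levi}. Since $3\nmid\theta(1)$, the element $s$ centralizes a Sylow $3$-subgroup of $S^*$. As for $p\geq5$, we may assume condition (a) unless $\bar S$ is $D_4(q)$ or ${}^3D_4(q)$.

In types $B_n$, $C_n$ and $D_n$ the prime $3$ is good, so (b) holds. In particular $\theta$ is almost $3$-rational if $t^3=1$. This settles ${}^3D_4(q)$, whose Sylow $3$-subgroups have centre of order $3$. For $D_4(q)$, we may assume that a Sylow $3$-subgroup of $\Out(S)_\theta$ lies in the direct product of the field automorphisms with the group generated by a triality $\tau$. If it does not contain $\tau$, then it is cyclic and (a) holds. If it contains $\tau$, then the class of $t$ is $\tau$-stable and has $3'$-size. So $t$ is central in a Sylow $3$-subgroup of $S^*\langle\tau\rangle$. This subgroup is isomorphic to the Sylow subgroup $T\rtimes W$ of $F_4(q)$, whose centre lies in $C_T(w)$. Hence $t^3=1$.

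Finally let $\bG$ have type $E_7$. If $t=1$, take a regular embedding of $\bG$. Then $\theta$ lies under a character in the series of a $3'$-element, which is almost $3$-rational by Lemma~\ref{lem:SV}. That character has at most two constituents on $S$, so $\sigma_3$ fixes $\theta$. Suppose that $t\neq1$. The Weyl group of $C^\circ_{\bG^*}(s)$ contains a Sylow $3$-subgroup of the Weyl group of $E_7$, of order $81$. The only proper reflection subgroups of order divisible by $81$ have type $E_6$. So $C^\circ_{\bG^*}(s)=C_{\bG^*}(t)$ is a Levi subgroup of type $E_6$. Thus $\delta$ is the product of a linear character of $3'$-order and a unipotent character of $3'$-degree. The only irrational unipotent characters of $E_6^{\pm}(q)$ are two cuspidal ones \cite{Ge}, and their degrees are divisible by $(q^2-1)^4/3$, hence by $3$. So $\delta$ is $3$-rational, and (b) holds.
\end{proof}

This completes the proof of Theorem~\ref{thm:simple}, and with it the proofs of Theorems~\ref{thm:model}, \ref{thm:A} and~\ref{thm:B}.

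\begin{proof}[Proof of Corollary~\ref{cor:C}]
Nonlinear irreducible characters of $P$ have degree divisible by $p$. So $[\chi_{P^r},1_{P^r}]$ is congruent modulo $p$ to the number of linear constituents of $\chi_P$ of order at most $r$. For $r=p^{f-1}$ it is divisible by $p$, by Theorem~\ref{thm:B}. For $r=p^f$ it is congruent to $\chi(1)$, by Lemma~\ref{lem:orbit} with $s=t=p^f$. The difference counts the constituents of order $p^f$.
\end{proof}

We close by showing that equality occurs in Theorem~\ref{thm:A} for characters of degree divisible by $p$ in groups that are not $p$-solvable.

\begin{exa}
Let $p\geq5$ and $f\geq2$, and let $G=\GL_p(q)$ with $q$ odd and $p^f\mid q-1$. Let $\zeta$ and $\varepsilon$ be characters of $\mathbb{F}_q^\times$ of orders $p^f$ and $2$, and put $\omega=\zeta^{p^{f-1}}$. The characters $\varepsilon\zeta,\ \zeta\omega,\ \dots,\ \zeta\omega^{p-1}$ are distinct, so they define an irreducible principal series character $\chi$. Its degree is $\prod_{i=1}^p(q^i-1)/(q-1)$, which has $p$-part $p$. The automorphism $\sigma_{p^{f-1}}$ sends $\zeta$ to $\zeta\omega$. It moves $\chi$, so $c(\chi)_p=p^f$. It fixes $\chi_P$, because $\varepsilon$ is trivial on $p$-elements. Hence $|\Q_{p^f}:\Q_p(\chi_P)|=p=\chi(1)_p$.
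\end{exa}

\begin{thebibliography}{99}

\bibitem{BDR} C.~Bonnaf\'e, J.-F.~Dat and R.~Rouquier, Derived categories and Deligne--Lusztig varieties II, \emph{Ann. of Math.} 185 (2017), 609--670.

\bibitem{BR} C.~Bonnaf\'e and R.~Rouquier, Cat\'egories d\'eriv\'ees et vari\'et\'es de Deligne--Lusztig, \emph{Publ. Math. IH\'ES} 97 (2003), 1--59.

\bibitem{CE} M.~Cabanes and M.~Enguehard, \emph{Representation Theory of Finite Reductive Groups}, Cambridge Univ. Press, 2004.

\bibitem{Atlas} J.~H.~Conway, R.~T.~Curtis, S.~P.~Norton, R.~A.~Parker and R.~A.~Wilson, \emph{Atlas of Finite Groups}, Clarendon Press, 1985.

\bibitem{DM} F.~Digne and J.~Michel, Groupes r\'eductifs non connexes, \emph{Ann. Sci. \'Ecole Norm. Sup.} 27 (1994), 345--406.

\bibitem{FS} P.~Fong and B.~Srinivasan, The blocks of finite general linear and unitary groups, \emph{Invent. Math.} 69 (1982), 109--153.

\bibitem{Ge} M.~Geck, Character values, Schur indices and character sheaves, \emph{Represent. Theory} 7 (2003), 19--55.

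\bibitem{GM} M.~Geck and G.~Malle, \emph{The Character Theory of Finite Groups of Lie Type}, Cambridge Univ. Press, 2020.

\bibitem{GLS} D.~Gorenstein, R.~Lyons and R.~Solomon, \emph{The Classification of the Finite Simple Groups, Number 3}, Amer. Math. Soc., 1998.

\bibitem{H1} N.~N.~Hung, Problems on the conductor of finite group characters, arXiv:2512.18042.

\bibitem{H2} N.~N.~Hung, On the $p$-rationality of Deligne--Lusztig characters, arXiv:2608.17871.

\bibitem{HNT} N.~N.~Hung, G.~Navarro and P.~H.~Tiep, Primes and the field of values of characters, arXiv:2601.15987.

\bibitem{I} I.~M.~Isaacs, \emph{Character Theory of Finite Groups}, Academic Press, 1976.

\bibitem{IN} I.~M.~Isaacs and G.~Navarro (2024), Theorem~A and Question~D, as quoted in \cite{ZL} and \cite[Section~5]{H1}.

\bibitem{Nav} G.~Navarro, \emph{Character Theory and the McKay Conjecture}, Cambridge Univ. Press, 2018.

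\bibitem{NT19} G.~Navarro and P.~H.~Tiep, Sylow subgroups, exponents, and character values, \emph{Trans. Amer. Math. Soc.} 372 (2019), 4263--4291.

\bibitem{NT21} G.~Navarro and P.~H.~Tiep, The fields of values of characters of degree not divisible by $p$, \emph{Forum Math. Pi} 9 (2021), e2.

\bibitem{Ru} L.~Ruhstorfer, Derived equivalences and equivariant Jordan decomposition, \emph{Represent. Theory} 26 (2022); arXiv:2010.04468.

\bibitem{RS} L.~Ruhstorfer and A.~A.~Schaeffer Fry, The Isaacs--Navarro Galois conjecture, preprint, 2025.

\bibitem{SV} B.~Srinivasan and C.~R.~Vinroot, Galois group action and Jordan decomposition of characters of finite reductive groups with connected center, \emph{J. Algebra} 558 (2020), 708--727.

\bibitem{Ta} J.~Taylor, Action of automorphisms on irreducible characters of symplectic groups, \emph{J. Algebra} 505 (2018), 211--246.

\bibitem{TZ} P.~H.~Tiep and A.~E.~Zalesskii, Unipotent elements of finite groups of Lie type and realization fields of their complex representations, \emph{J. Algebra} 271 (2004), 327--390.

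\bibitem{ZL} Y.~Zhou and H.~Liu, On character conductors and Sylow $p$-subgroups, arXiv:2611.17993.

\end{thebibliography}

\end{document}
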